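\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[a4paper,text={140mm,240mm},centering]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{thm}{section} \numberwithin{equation}{section}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\sY}{{\mathcal Y}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\fB}{{\mathfrak B}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\dR}{{\rm dR}}
\newcommand{\cris}{{\rm cris}}
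\newcommand{\ch}{{\rm ch}}

\begin{document}

\title[$p$-adic deformation and absolute Hodge classes]{$p$-adic deformation and absolute Hodge classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the $p$-adic variational Hodge conjecture with the classical conjectures on algebraic cycles. On any smooth projective $p$-adic scheme, a cycle class of the closed fibre lies in the Hodge filtration if and only if it is absolute Hodge, and even motivated, on the generic fibre, provided that $p$ is large relative to the degrees and the ramification. In this range the $p$-adic conjecture is equivalent to Grothendieck's variational Hodge conjecture, and it holds for threefolds.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
Two conjectures predict that an algebraic cycle class deforms whenever Hodge theory allows it to. One of them concerns complex families, the other concerns lifting from characteristic $p$ to characteristic zero. Our purpose is to show that they agree when $p$ is large.

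The first is due to Grothendieck \cite[Footnote~13]{Gr}. Throughout, a de Rham class is called algebraic if it is a $\Q$-linear combination of cycle classes.

\begin{conj}\label{VHC}
Let $\sY\to B$ be a smooth projective morphism to a smooth connected complex variety. A horizontal section of $H^{2r}_\dR(\sY/B)$ which is algebraic on one fibre is algebraic on every fibre.
\end{conj}

By the theorem of the fixed part \cite[Sec.~4.1]{DH2}, such a section is a Hodge class on every fibre. So Conjecture~\ref{VHC} follows from the Hodge conjecture.

For the second conjecture, let $V$ be a \emph{$p$-adic ring}, by which we mean a complete discrete valuation ring of characteristic zero with perfect residue field $k$ of characteristic $p$. Let $\pi$ be a uniformizer, $e$ the absolute ramification index, $K$ the fraction field, and $W=W(k)$. For $X/V$ smooth and projective put $X_n=X\otimes V/\pi^n$. Berthelot and Ogus \cite{BO} give an isomorphism
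\[
\Phi: H^i_\dR(X_K/K)\xrightarrow{\sim}H^i_\cris(X_1/W)\otimes_WK .
\]
The $p$-adic variational Hodge conjecture of Fontaine and Messing reads as follows, see \cite[Conj.~1.2]{BEK} and \cite[Conj.~1.3]{AMMN}.

\begin{conj}\label{FM}
Let $\xi_1\in K_0(X_1)_\Q$, and suppose that $\Phi^{-1}\ch_r(\xi_1)$ lies in $F^rH^{2r}_\dR(X_K/K)$ for all $r$. Then $\ch(\xi_1)=\ch(\xi|_{X_1})$ for some $\xi\in K_0(X)_\Q$.
\end{conj}

The case of divisors is proved in \cite{BO}. Bloch, Esnault and Kerz \cite{BEK} show that the hypothesis is equivalent to the existence of a lift of $\xi_1$ to $(\varprojlim K_0(X_n))_\Q$, when $V=W$ and $p>\dim X_1+6$. After work of Beilinson \cite{Be}, both restrictions were removed by Antieau, Mathew, Morrow and Nikolaus \cite{AMMN}, and semistable schemes are treated in \cite{BLMP}. These lifts are formal. They do not say whether $\Phi^{-1}\ch_r(\xi_1)$ is a Hodge class on the complex variety defined by $X_K$, which it must be if it is algebraic. Indeed, it is pointed out in \cite{BEK} that no $p$-adic counterpart of the absolute Hodge conjecture is known to account for Conjecture~\ref{FM}. Maulik and Poonen \cite{MP} prove that Conjecture~\ref{FM} implies Conjecture~\ref{VHC}. We prove the converse in a stable range.

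Two definitions are needed. A coherent sheaf on $\PP^M$ over a noetherian local ring has \emph{complexity $\le D$} if $M\le D$, the sheaf is flat over the ring, and its closed fibre is the cokernel of a map between two direct sums of at most $D$ line bundles $\sO(j)$ with $|j|\le D$. The complexity of a closed subscheme is that of its structure sheaf. Next, let $Y,Y'$ be smooth and projective over a field $K$ of characteristic zero. A class $\alpha\in H^{2r}_\dR(Y/K)$ is a \emph{flat deformation} of $\alpha'\in H^{2r}_\dR(Y'/K)$ if, over $\bar K$, the two are values of one horizontal section of $H^{2r}_\dR(\sY/B)$, where $\sY\to B$ is a smooth projective family over a smooth connected variety which has $Y$ and $Y'$ among its fibres.

Our main result is proved in Section~\ref{sec.main}.

\begin{thm}\label{MainThm}
For every $D$ there is a constant $c=c(D)$ with the following property. Let $V$ be a $p$-adic ring and let $X\subset\PP^M_V$ be smooth over $V$, of complexity $\le D$. Let $G_1,\dots,G_A$ be coherent sheaves on $X_n$ of complexity $\le D$, and put $\xi_1=\sum_{i=1}^A\pm[G_i|_{X_1}]$, with any signs. Assume
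\begin{equation}\label{range}
\frac ne\ \ge\ c\,\Big(\frac1p+\frac{\log A}{\log p}\Big).
\end{equation}
Then for each $r$ the following are equivalent for $\alpha=\Phi^{-1}\ch_r(\xi_1)$:
\begin{itemize}
\item[(a)] $\alpha$ lies in $F^rH^{2r}_\dR(X_K/K)$;
\item[(b)] $\alpha$ is a flat deformation of an algebraic class;
\item[(c)] $\alpha$ is motivated in the sense of Andr\'e \cite{An};
\item[(d)] $\alpha$ is an absolute Hodge class in the sense of Deligne \cite{DAH}.
\end{itemize}
\end{thm}

In (c) and (d) one descends $X_K$ and $\alpha$ to a finitely generated subfield $L\subset K$ and embeds $L$ in $\CC$. We call the resulting pair a \emph{complex model}.

The principal case is $V=W$ and $n=1$. Then nothing is assumed about lifting the sheaves, and \eqref{range} holds for $p\ge\max(2c,A^{2c})$. Subvarieties of $\PP^M_k$ of bounded degree have bounded complexity \cite{Kl}. So for large $p$ the theorem covers every cycle on $X_1$ whose components have bounded degree and whose total multiplicity is at most $p^{1/2c}$, and it does so for all lifts $X\subset\PP^M_W$ of $X_1$ at once.

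\begin{cor}\label{cor.FM}
Let $X$ and $\xi_1$ be as in Theorem~\ref{MainThm}. Conjecture~\ref{FM} holds for $\xi_1$ if Conjecture~\ref{VHC} holds, or if the Hodge conjecture holds for the complex models of $X_K$. It holds unconditionally if $\dim X_1\le3$, or if $X_{\bar K}$ is a uniruled fourfold.
\end{cor}

\begin{cor}\label{cor.equiv}
Conjecture~\ref{VHC} is equivalent to the following statement: for every $D$ and all but finitely many primes $p$, Conjecture~\ref{FM} holds over $W(\bar{\mathbb F}_p)$ for all $X$ and $\xi_1=[G_1]-[G_2]$ with $X,G_1,G_2$ of complexity $\le D$. It is also equivalent to the same statement for infinitely many $p$.
\end{cor}

Three remarks explain the scope of these results.
\begin{itemize}
\item[(i)] We do not prove Conjecture~\ref{FM} in general, nor deduce all of it from the Hodge conjecture. For fixed $p$, cycles of large degree remain out of reach. The graph of Frobenius, whose degree grows with $p$, is an example. The only cycles we produce on $X$ come from known cases of the Hodge conjecture.
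\item[(ii)] The content lies in the uniformity of $c$. For fixed $X/V$ and $n$ large in terms of $X$, the sheaves $G_i|_{X_1}$ lift to $X$ by Greenberg's theorem \cite{Gre}. In the range \eqref{range} they need not lift to $X$.
\item[(iii)] Conjecture~\ref{FM} is closely related to questions on the transcendence of $p$-adic periods, see Ancona and Fr\u{a}\c{t}il\u{a} \cite{AF}. Our proof uses no transcendence theory, and it makes no assumption on the Hodge numbers, the monodromy or the motive of $X$.
\end{itemize}

Here is the idea of the proof, for $V=W$ and $n=1$. When $p$ is large, the sheaves $G_i$ lift to \emph{some} lift $X'$ of $X_1$. The class $\alpha$ is the $p$-adic parallel transport to $X$ of an algebraic class $\alpha'$ on $X'$. Condition (a) says that $X$ is a zero of certain power series centred at $X'$. Over $\CC$ the same series define the Hodge locus of $\alpha'$, which is algebraic by the theorem of Cattani, Deligne and Kaplan \cite{CDK}. But this describes only the germ at $X'$. In the $p$-adic disc the series can have further zeros, as the equation $u(u-b)=0$ has when $0\ne b\in pW$, and complex geometry says nothing about those.

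We remove these zeros by the choice of $X'$. In Section~\ref{sec.div} we show that a germ controls the zeros in a disc whose radius depends on finitely many leading coefficients. In Sections~\ref{sec.leaves} and~\ref{sec.base} we stratify the space of sheaves and multiplicities so that these coefficients are invertible on each stratum, and we choose $X'$ inside the right stratum. Section~\ref{sec.hodge} supplies the complex input, and Section~\ref{sec.conj} proves the corollaries.

The division procedure goes back to Hironaka \cite{Hi} and Grauert \cite{Gra}, and its behaviour in families to Bierstone and Milman \cite{BM}. The induction in Section~\ref{sec.base} follows the pattern of \cite{Gre}, and the shape of Corollary~\ref{cor.equiv} recalls the theorem of Ax and Kochen \cite{AK}. Reading the Gau{\ss}--Manin power series both $p$-adically and over $\CC$ is a basic step in the work of Lawrence and Venkatesh \cite{LV}. Hodge loci modulo large primes are studied, with other aims, by Urbanik \cite{Ur} and Movasati \cite{Mo}.

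\section{Parallel transport in a residue disc}\label{sec.cris}

\noindent
We fix notation and recall the facts on de Rham and crystalline cohomology that we need.

The valuation $v$ of a $p$-adic ring $V$ is normalized by $v(p)=1$. For real $\nu>0$ put $V_\nu=V/\{v\ge\nu\}$, so that $V/\pi^n=V_{n/e}$. We say that two points \emph{agree to order $\nu$} if they have the same reduction to $V_\nu$. We write $V\langle\lambda\rangle$ for the $p$-adic completion of $V[\lambda]$, and $K\langle\lambda\rangle=V\langle\lambda\rangle[1/p]$.

For a smooth projective scheme over a noetherian $\Q$-algebra, relative de Rham cohomology and the graded pieces of its Hodge filtration are locally free and commute with base change \cite[Thm.~5.5]{DLef}. A coherent sheaf which is flat over the base has a finite locally free resolution. It therefore has a Chern character in relative de Rham cohomology, which also commutes with base change.

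For $X/V$ smooth and projective and $\xi\in K_0(X)_\Q$ one has
\begin{equation}\label{chcomp}
\Phi(\ch_r(\xi_K))=\ch_r(\xi|_{X_1}),
\end{equation}
see \cite[Sec.~3]{BO} and \cite[Sec.~1.2]{AMMN}. The variation of $\Phi$ with the lift is described by the following standard property of the convergent isocrystal of a smooth proper morphism; see \cite[Sec.~2]{BO}, \cite[Sec.~3]{Og}, and \cite[Sec.~4]{MP} for an exposition.

\begin{prop}\label{transport}
Let $\sY$ be smooth and projective over $V\langle\lambda\rangle$, with reduction $X_1\times\A^1_k$ modulo $\pi$. There is a horizontal isomorphism
\[
H^i_\dR(\sY_K/K\langle\lambda\rangle)\xrightarrow{\sim}H^i_\cris(X_1/W)\otimes_WK\langle\lambda\rangle,
\]
for the trivial connection on the right, which induces $\Phi$ on the fibres at $\lambda=0$ and $\lambda=1$. In particular $\Phi(\alpha(0))=\Phi(\alpha(1))$ for every horizontal section $\alpha$.
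\end{prop}

\section{Division of power series}\label{sec.div}

\noindent
This section gives a radius within which membership in a formal ideal implies vanishing on its $p$-adic zero set. Let $u=(u_1,\dots,u_d)$. For $\theta\ge0$, we call a series $\sum c_\mu u^\mu\in K[[u]]$ \emph{$\theta$-integral} if $v(c_\mu)\ge-\theta|\mu|$ for all $\mu\in\N^d$. We call it \emph{$\theta$-bounded} if a nonzero constant multiple is $\theta$-integral.

\begin{prop}\label{division}
Let $B$ be an integral domain of characteristic zero and let $f_1,\dots,f_l\in B_\Q[[u]]$. There are $h\in B\smallsetminus\{0\}$ and $\delta\in(0,1]$ with the following property.

Let $V$ be any $p$-adic ring and let $\psi:B\to V$ be a homomorphism such that $\psi(h)\ne0$ and the $\psi(f_j)$ are $\theta$-integral. Let $f$ be a $\theta$-bounded element of the ideal $J_\psi=(\psi(f_1),\dots,\psi(f_l))\subset K[[u]]$. Then $f$ vanishes at every common zero $u^0\in V^d$ of the $\psi(f_j)$ which satisfies
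\[
v(u^0_i)>\frac{2}{\delta}\big(\theta+v(\psi(h))\big)\qquad(1\le i\le d).
\]
\end{prop}

\begin{proof}
Choose $\omega_1,\dots,\omega_d\in[1,2]$ linearly independent over $\Q$, and give $u^\mu$ the weight $\omega(\mu)=\sum\omega_i\mu_i\ge|\mu|$. Distinct monomials have distinct weights, and only finitely many have weight below a given bound. The \emph{initial exponent} of a nonzero series is the exponent of its term of least weight.

\medskip
{\em 1st step: definition of $h$ and $\delta$.}
Let $J=(f_1,\dots,f_l)\subset B_\Q[[u]]$, and let $\Gamma$ be the set of initial exponents of the nonzero elements of $J$. By Dickson's lemma $\Gamma$ is a finite union of sets $\gamma_i+\N^d$. Choose $g_i=\sum_jq_{ij}f_j$ with initial exponent $\gamma_i$. After truncating the $q_{ij}$ and multiplying by an integer, we may assume that $q_{ij}\in B[u]$ and that the initial coefficient $b_i$ of $g_i$ lies in $B$. Put $h=\prod b_i$. Since the weights form a discrete set, there is $\delta\in(0,1]$ such that for all $i$
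\begin{equation}\label{gap}
\omega(\mu)>\omega(\gamma_i)\quad\Longrightarrow\quad(1-\delta)\,\omega(\mu)\ge\omega(\gamma_i).
\end{equation}
For $\gamma\in\Gamma$ choose $i$ with $\gamma\in\gamma_i+\N^d$ and put $g_\gamma=b_i^{-1}u^{\gamma-\gamma_i}g_i$. This series has coefficients in $B'=B_\Q[1/h]$ and initial term $u^\gamma$.

\medskip
{\em 2nd step: every nonzero element of $J_\psi$ has its initial exponent in $\Gamma$.}
The corresponding claim holds for $J\cdot B'[[u]]$: given a nonzero combination $\sum q_jf_j$, we can truncate the $q_j$ and clear denominators without changing its initial exponent. Fix a bound $\omega_0$ and work modulo the monomials of weight $>\omega_0$. By repeatedly subtracting initial terms, we see that each $u^\mu f_j$ is a $B'$-linear combination of the $g_\gamma$. The map $\psi$ extends to $B'\to K$, so the image of $J_\psi$ is spanned over $K$ by the $\psi(g_\gamma)$. These have the distinct initial terms $u^\gamma$. As $\omega_0$ is arbitrary, the claim follows.

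\medskip
{\em 3rd step: the initial terms dominate.}
Put $\rho=(\theta+v(\psi(h)))/\delta\ge\theta$ and
\[
v_\rho\Big(\sum c_\mu u^\mu\Big)=\inf_\mu\big(v(c_\mu)+\rho\,\omega(\mu)\big).
\]
The series $\psi(g_i)$ is $\theta$-integral and $v(\psi(b_i))\le v(\psi(h))$. So for $\mu\ne0$ the coefficient of $u^\mu$ in $\psi(b_i^{-1}g_i)$ has valuation at least
\[
-\theta|\mu|-v(\psi(h))\ \ge\ -\rho\,\delta\,\omega(\mu).
\]
By \eqref{gap} this gives $v_\rho(\psi(g_\gamma))=\rho\,\omega(\gamma)$ for all $\gamma\in\Gamma$.

\medskip
{\em 4th step: division.}
Put $f^{(0)}=f$. If $f^{(j)}\ne0$ has initial term $c_ju^{\mu_j}$, then $\mu_j\in\Gamma$ by the second step, and we put
\[
f^{(j+1)}=f^{(j)}-c_j\psi(g_{\mu_j})\in J_\psi .
\]
By the third step $v_\rho(f^{(j)})\ge v_\rho(f)>-\infty$ for all $j$. The hypothesis on $u^0$ gives $\rho'>\rho$ with $v(u^0_i)\ge\rho'\omega_i$ for all $i$, so all these series converge at $u^0$. Each $\psi(g_\gamma)$ is a polynomial combination of the $\psi(f_j)$ and hence vanishes at $u^0$. Thus $f(u^0)=f^{(j)}(u^0)$ for all $j$. If some $f^{(j)}$ is zero we are done. Otherwise $\omega(\mu_j)\to\infty$, and
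\[
v(f(u^0))\ \ge\ v_\rho(f)+(\rho'-\rho)\,\omega(\mu_j)\ \longrightarrow\ \infty .\qedhere
\]
\end{proof}

\section{Leaves of a connection}\label{sec.leaves}

\noindent
We now set up the power series to which Proposition~\ref{division} will be applied. In this section and the next the connection is arbitrary.

\begin{defn}\label{chart}
A \emph{chart} consists of
\begin{itemize}
\item[(a)] an affine scheme $S=\Spec R$, flat and of finite type over $\Z$, with elements $z_1,\dots,z_d\in R$ which define an \'etale map $S_\Q\to\A^d_\Q$;
\item[(b)] a free $R_\Q$-module $H$ with basis $\eta_1,\dots,\eta_\kappa$ and an integrable connection $\nabla$;
\item[(c)] a submodule $F\subset H$ spanned by $\eta_{l+1},\dots,\eta_\kappa$.
\end{itemize}
\end{defn}

Fix a chart. Let $R'=R[w_1,\dots,w_\kappa]$ and $E=\Spec R'$. We regard $E_\Q$ as the total space of $H$, with tautological section $\sum w_j\eta_j$. Then $F$ is given by $w_1=\dots=w_l=0$. Let $\partial_i=\partial/\partial z_i$, and extend $\partial_i$ to a derivation of $R'_\Q$ by the rule
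\[
\sum_j\partial_i(w_j)\,\eta_j=-\sum_jw_j\,\nabla_{\partial_i}\eta_j .
\]
These derivations commute, since $\nabla$ is integrable. Fix an integer $N\ge1$ such that $N\partial_i(R')\subset R'$ for all $i$ and $N\cdot\Omega^1_{R/\Z[z]}=0$.

For a $\Q$-algebra $L$ and a point $y\in E(L)$ we have the Taylor homomorphism
\[
\tau_y:R'\otimes L\to L[[u]],\qquad\tau_y(\varphi)=\sum_\mu(\partial^\mu\varphi)(y)\,\frac{u^\mu}{\mu!}.
\]
It satisfies $\tau_y(z_i)=z_i(y)+u_i$, and $\sum\tau_y(w_j)\eta_j$ is the formal horizontal section through $y$. The locus where this section lies in $F$ is defined by the ideal
\[
J_y=(\tau_y(w_1),\dots,\tau_y(w_l))\subset L[[u]].
\]

\begin{defn}\label{closure}
If $L$ is a field, let $Y(y)\subset E_L$ be the closed subscheme defined by the ideal $\tau_y^{-1}(J_y)$.
\end{defn}

So $Y(y)$ is the Zariski closure of the formal germ in which the leaf through $y$ meets $F$.

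Now let $V$ be a $p$-adic ring, and put
\begin{equation}\label{theta}
\theta=v(N)+2/p .
\end{equation}
We have $v(\mu!)\le|\mu|/(p-1)\le2|\mu|/p$. Hence $\tau_y(\varphi)$ is $\theta$-integral for $y\in E(V)$ and $\varphi\in R'$, and it is $\theta$-bounded for $\varphi\in R'\otimes K$. We call two points of $S(V)$ \emph{close} if they agree to some order $\nu>2\theta$.

\begin{lem}\label{path}
Let $y\in E(V)$ lie above $s\in S(V)$, let $x\in S(V)$ be close to $s$, and put $u^0=z(x)-z(s)$. Then $\varphi\mapsto\tau_y(\varphi)(\lambda u^0)$ defines a morphism $\Spec V\langle\lambda\rangle\to E$ which is constant modulo $\pi$. Its value at $\lambda=0$ is $y$, and its value at $\lambda=1$ lies above $x$.
\end{lem}

\begin{proof}
Let $x$ and $s$ agree to order $\nu>2\theta$. The coefficient of $\lambda^j$ in $\tau_y(\varphi)(\lambda u^0)$ has valuation at least $j(\nu-\theta)$. This proves everything except the last claim. Let $x'\in S(V)$ be the point below the value at $\lambda=1$. Then $z(x')=z(x)$, and $x'$ and $x$ agree to order $\nu-\theta>v(N)$. Let $I\subset R\otimes_{\Z[z]}R$ be the ideal of the diagonal, and let $\mathfrak a\subset V$ be the ideal generated by its image under $(x,x')$. Since $NI\subset I^2$, we have $N\mathfrak a\subset\mathfrak a^2$. All elements of $\mathfrak a$ have valuation $>v(N)$, so $\mathfrak a=0$.
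\end{proof}

We denote the value at $\lambda=1$ by $y(x)\in E(V)$. It is the parallel transport of $y$ to $x$.

\section{Choice of the base point}\label{sec.base}

\noindent
We show here that an approximate point of a family of initial conditions can be lifted to an exact point whose formal germ controls the parallel transport. The family depends on integer parameters $a=(a_1,\dots,a_m)$, which the lifting must leave unchanged. We write $\Z[\mathbf a]$ for the polynomial ring in $m$ variables. A homomorphism from a $\Z[\mathbf a]$-algebra lies \emph{above $a$} if it sends these variables to $a_1,\dots,a_m$.

\begin{lem}\label{hensel}
Let $B$ be an integral domain of characteristic zero and of finite type over $\Z[\mathbf a]$, and let $\mathfrak p=\ker(\Z[\mathbf a]\to B)$. There is $h'\in B\smallsetminus\{0\}$ with the following property. Let $a\in\Z^m$ be a zero of $\mathfrak p$, and let $t:B\to V_\nu$ be a homomorphism above $a$ with $v(t(h'))<\nu/2$. Then some homomorphism $\tilde t:B\to V$ above $a$ agrees with $t$ to order $\nu/2$.
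\end{lem}

\begin{proof}
Write $B=B_0[Z_1,\dots,Z_q]/I$ with $B_0=\Z[\mathbf a]/\mathfrak p$. The map $\Spec B\to\Spec B_0$ is smooth at the generic point. So there are $P_1,\dots,P_b\in I$, a $b\times b$ minor $\Delta\notin I$ of their Jacobian matrix with respect to $Z$, and $g\notin I$ with $gI\subset(P_1,\dots,P_b)$. Let $h'$ be the image of $\Delta g$.

Map $B_0$ to $V$ by $a$, and lift $t(Z)$ to $Z^0\in V^q$. Then $v(P_i(Z^0))\ge\nu>2v(\Delta(Z^0))$. Newton's lemma gives a common zero $Z^1\in V^q$ of the $P_i$ which agrees with $Z^0$ to order $\nu-v(\Delta(Z^0))>\nu/2$. As $v(g(Z^0))<\nu/2$, we have $g(Z^1)\ne0$. Hence $I$ vanishes at $Z^1$.
\end{proof}

For a finite set $\fB\subset\Z[\mathbf a]$ and $a\in\Z^m$ put
\[
\beta(a)=\max\big(\{0\}\cup\{v(b(a)):b\in\fB,\ b(a)\ne0\}\big).
\]

\begin{thm}\label{basepoint}
Fix a chart, an affine scheme $T$ of finite type over $\Z[\mathbf a]$, and a morphism $\sigma:T\to E$. There are a constant $c\ge1$ and a finite set $\fB\subset\Z[\mathbf a]$ with the following property.

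Let $V$ be a $p$-adic ring, $x\in S(V)$, $a\in\Z^m$ and $\nu\ge c\,(1/p+\beta(a))$. Let $t\in T(V_\nu)$ lie above $a$ and above the reduction of $x$. Then there is $\tilde t\in T(V)$ above $a$, congruent to $t$ modulo $\pi$, such that $y=\sigma(\tilde t)$ lies above a point close to $x$ and
\[
y(x)\in F\quad\Longrightarrow\quad y(x)\in Y(y)(K).
\]
\end{thm}

\begin{proof}
The assertion remains true when $c$ and $\fB$ are enlarged. We always include $N$ in $\fB$, so that \eqref{theta} gives
\begin{equation}\label{thetanu}
\theta\le2\nu/c .
\end{equation}
By noetherian induction we may assume that the theorem holds for all proper closed subschemes of $T=\Spec B$. There is nothing to prove if $T$ is empty.

Suppose that $B$ is not a domain. Then a product $\mathfrak q_1\cdots\mathfrak q_j$ of nonzero prime ideals is zero. So for some $i$ all elements of $t(\mathfrak q_i)$ vanish in $V_{\nu/j}$, and the reduction of $t$ to $V_{\nu/j}$ is a point of $\Spec B/\mathfrak q_i$. We take for $\fB$ the union of the sets belonging to these subschemes, and for $c$ the largest of their constants multiplied by $j$.

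Suppose that $B$ is a domain. Include in $\fB$ a set of generators of $\mathfrak p=\ker(\Z[\mathbf a]\to B)$. For each generator $b$, the existence of $t$ gives $v(b(a))\ge\nu>\beta(a)$, whence $b(a)=0$. So $a$ is a zero of $\mathfrak p$. This is impossible if $B$ has positive characteristic, and the assertion is then empty. Assume that $B$ has characteristic zero. Regard $\sigma$ as a point of $E(B_\Q)$, and apply Proposition~\ref{division} to the series $f_j=\tau_\sigma(w_j)$, $1\le j\le l$. This gives $h$ and $\delta$. Let $h'$ be as in Lemma~\ref{hensel}. Let $c'$ and $\fB'$ belong to the proper closed subscheme $T'=\Spec B/hh'$. Include $\fB'$ in $\fB$ and put $c=32c'/\delta$.

\medskip
{\em Case 1: $t(hh')$ vanishes in $V_{\delta\nu/16}$.} Then $t$ induces a point of $T'(V_{\delta\nu/16})$, and the theorem for $T'$ applies.

\medskip
{\em Case 2: $v(t(hh'))<\delta\nu/16$.} Lemma~\ref{hensel} gives $\tilde t\in T(V)$ above $a$ which agrees with $t$ to order $\nu/2$. In particular $v(\tilde t(h))<\delta\nu/16$. Let $y=\sigma(\tilde t)$ and let $s$ be its image in $S(V)$. Then $s$ and $x$ agree to order $\nu/2$. By \eqref{thetanu} we have $\theta\le\delta\nu/16$. So $s$ is close to $x$, and $u^0=z(x)-z(s)$ satisfies
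\[
v(u^0_i)\ \ge\ \frac\nu2\ >\ \frac2\delta\big(\theta+v(\tilde t(h))\big).
\]
Suppose $y(x)\in F$. Then $u^0$ is a common zero of the $\theta$-integral series $\tilde t(f_j)=\tau_y(w_j)$. If $\varphi$ lies in the ideal of $Y(y)$, then $\tau_y(\varphi)$ is a $\theta$-bounded element of $J_y$. Proposition~\ref{division} gives $\varphi(y(x))=\tau_y(\varphi)(u^0)=0$.
\end{proof}

\section{Hodge loci}\label{sec.hodge}

\noindent
We identify the points of $Y(y)$ for the Gau{\ss}--Manin connection. Call a chart \emph{geometric} if it comes with a smooth projective morphism $\sX\to S$ such that $H=H^{2r}_\dR(\sX_\Q/S_\Q)$, with its Gau{\ss}--Manin connection, and $F=F^rH$.

We use the theorem of Cattani, Deligne and Kaplan \cite[Thm.~1.1]{CDK} in the following form. For a polarizable variation of integral Hodge structure of weight $2r$ on a smooth complex variety, every connected component of the locus of integral classes of type $(r,r)$ is an algebraic variety, finite over the base.

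\begin{prop}\label{hodgelocus}
Fix a geometric chart and a field $K$ of characteristic zero. Let $y\in E(K)$ be an algebraic class. Then every $y_1\in Y(y)(K)$ is a flat deformation of $y$.
\end{prop}

\begin{proof}
By Krull's intersection theorem, the ideal of $Y(y)$ is the intersection over $j$ of the kernels of the linear maps
\[
R'\otimes K\to K[[u]]/(J_y+(u)^j).
\]
So the formation of $Y(y)$ commutes with field extensions. We may therefore assume that $K$ is finitely generated, and embed $\bar K$ in $\CC$.

The series $\tau_y$ converge on a small complex polydisc $U$ and define a holomorphic map $g:U\to E(\CC)$. This is the horizontal section through $y$, in the coordinates $z-z(y)$. Let $Z=g^{-1}(F)$. Since $y$ is algebraic, a fixed positive multiple of $(2\pi i)^{-r}g(u)$ is an integral class for all $u\in U$. So $Z$ is the germ at $y$ of the locus of Hodge classes.

By \cite{CDK}, the connected component of this locus through $y$ is an algebraic variety, finite over $S_\CC$. Let $B_1,\dots,B_q$ be resolutions of those of its irreducible components which pass through $y$. On $B_j$ the tautological class is a horizontal holomorphic section of the pullback of $H$. This section is algebraic, because the Gau{\ss}--Manin connection has regular singularities \cite[II, Thms.~5.9 and 7.9]{DEq}. It defines a morphism $B_j\to E_\CC$, which is proper since $B_j\to S_\CC$ is proper. The union $Y'$ of the images is thus Zariski closed, and it contains $g(Z)$ after shrinking $U$.

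If $\varphi\in R'\otimes\CC$ vanishes on $Y'$, then $\tau_y(\varphi)$ vanishes on $Z$. By R\"uckert's Nullstellensatz a power of $\tau_y(\varphi)$ lies in $J_y$. Hence $Y(y)(\CC)\subset Y'$. So the image of some $B_j$ contains both $y$ and $y_1$.

We have found a smooth connected complex variety with a morphism to $E_\CC$ along which the tautological section is horizontal, and with two points mapping to $y$ and $y_1$. Spread these data out over a finitely generated $\bar K$-subalgebra of $\CC$, and specialize at a general $\bar K$-point. This gives the same data over $\bar K$.
\end{proof}

\section{Crystalline classes in the Hodge filtration}\label{sec.main}

\noindent
We prove a more precise form of Theorem~\ref{MainThm}, and then deduce the theorem from it.

\begin{thm}\label{precise}
For all $D$ and $m$ there are a constant $c$ and a finite set $\fB\subset\Z[\mathbf a]$ with the following property. Let $X\subset\PP^M_V$ be smooth of complexity $\le D$, and let $G_1,\dots,G_m$ be coherent sheaves on $X_n$ of complexity $\le D$. Let $a\in\Z^m$ with $n/e\ge c\,(1/p+\beta(a))$, and suppose that
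\[
\alpha=\Phi^{-1}\sum a_i\,\ch_r(G_i|_{X_1})\in F^rH^{2r}_\dR(X_K/K).
\]
Then there are a smooth projective lift $X'/V$ of $X_1$ and $V$-flat coherent sheaves $G_i'$ on $X'$ lifting $G_i|_{X_1}$, such that $\alpha$ is a flat deformation of $\sum a_i\,\ch_r(G'_{i,K})$.
\end{thm}

\begin{proof}
Only finitely many $r$ matter, so fix $r$. Let $\sX\to S_0$ and $Q\to S_0$ be the parameter spaces of Lemma~\ref{bounded}. By Lemma~\ref{charts}, the point of $S_0(V)$ defined by $X$ lifts to a point $x\in S(V)$ of one of finitely many geometric charts. The sheaves $G_i$ define a $V/\pi^n$-point of
\[
Q\times_{S_0}\dots\times_{S_0}Q\times_{S_0}S\qquad(m\text{ factors }Q).
\]
This point lies in a member $\Spec B_0$ of a fixed finite affine open cover. So we may fix $S$ and $B_0$.

Let $\sG_1,\dots,\sG_m$ be the universal sheaves on $\sX_{B_0}$. Choose an integer $N_1\ge1$ and elements $w_{ij}\in B_0$ such that
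\[
N_1\,\ch_r(\sG_i)=\sum_jw_{ij}\,\eta_j\quad\text{in }H\otimes_RB_0 .
\]
Put $T=\Spec B_0[\mathbf a]$, and define $\sigma:T\to E$ over $S$ by $w_j\mapsto\sum_i\mathbf a_iw_{ij}$. Let $c$ and $\fB$ be given by Theorem~\ref{basepoint}, and put $\nu=n/e$. The sheaves $G_i$ and the vector $a$ define a point $t\in T(V_\nu)$.

The theorem provides $\tilde t\in T(V)$ above $a$ and congruent to $t$ modulo $\pi$. This point gives a lift $X'$ of $X_1$ and flat lifts $G'_i$ of the $G_i|_{X_1}$. The class $y=\sigma(\tilde t)$ equals $N_1\sum a_i\ch_r(G'_{i,K})$.

Pull back $\sX$ along the morphism of Lemma~\ref{path}. We get a smooth projective scheme over $V\langle\lambda\rangle$ with constant reduction, whose fibres at $0$ and $1$ are $X'$ and $X$. It carries a horizontal section with values $y$ and $y(x)$. Proposition~\ref{transport} and \eqref{chcomp} give
\[
\Phi(y(x))=\Phi(y)=N_1\sum a_i\,\ch_r(G_i|_{X_1}).
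\]
So $y(x)=N_1\alpha$, and this lies in $F$. By Theorem~\ref{basepoint} it lies in $Y(y)(K)$. By Proposition~\ref{hodgelocus} it is a flat deformation of $y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainThm}]
The implication (b)$\Rightarrow$(c) is Andr\'e's deformation theorem \cite[Thm.~0.5]{An}: a flat section which is motivated on one fibre of a smooth projective family over a connected base is motivated on all fibres. Motivated classes are absolute Hodge \cite[Sec.~2.5]{An}, and Hodge classes lie in $F^r$. This gives (c)$\Rightarrow$(d)$\Rightarrow$(a).

For (a)$\Rightarrow$(b) we first bound the number of sheaves. The geometric fibres of $Q\to S_0$ have at most $m=m(D)$ connected components. Two points in one component are joined by a chain of smooth projective curves mapping to $Q$. By the K\"unneth formula, the corresponding sheaves have the same crystalline Chern character. So we may choose $m$ of the $G_i$, with repetitions if necessary, and renumber them so that
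\[
\ch(\xi_1)=\sum_{i=1}^ma_i\,\ch(G_i|_{X_1}),\qquad|a_i|\le A .
\]
Let $\fB$ be as in Theorem~\ref{precise}. There is $C=C(D)\ge2$ with $|b(a)|\le CA^C$ for all $b\in\fB$, and hence $p^{\beta(a)}\le CA^C$. If $A\ge2$ this gives
\[
\beta(a)\le(C+\log_2C)\frac{\log A}{\log p}.
\]
If $A=1$, then either $\beta(a)=0$, or $p\le C$ and $\beta(a)\le\log_2C\le(C\log_2C)/p$. So for a suitable $c(D)$, inequality \eqref{range} implies the hypothesis of Theorem~\ref{precise}.
\end{proof}

\begin{rmk}
Theorem~\ref{precise} also covers most multiplicities of arbitrary size. Let $P$ be the product of the nonzero members of $\fB$. For $n=1$ and $p\ge ce$, the theorem applies to every $a\in\Z^m$ with $p\nmid P(a)$. When $P$ is nonzero modulo $p$, this excludes a proportion at most $\deg(P)/p$ of the residue classes modulo $p$. The polynomial $P$ depends only on $D$ and $m$.
\end{rmk}

\begin{rmk}
For $n=1$, the bound on the ramification in Theorem~\ref{precise} is optimal up to the constant. Take an ordinary elliptic curve over $\bar{\mathbb F}_p$, and let $C$ and $C'$ be its lifts to $V=W[\zeta_p]$ with Serre--Tate parameters $1$ and $\zeta_p$. Here $e=p-1$. Multiplication by $p$ lifts to an isogeny $\varphi:C\to C'$, which is not divisible by $p$ because the identity does not lift. Let $X=C\times C'$, and let $G$ be the structure sheaf of the diagonal of $X_1$. Their complexities are bounded independently of $p$. The middle K\"unneth component of $\alpha=\Phi^{-1}\ch_1(G)$ corresponds to $\varphi/p$. So $\alpha$ lies in $F^1$ but is not integral. It is therefore not a flat deformation of the first Chern class of a sheaf.
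\end{rmk}

\section{The two variational Hodge conjectures}\label{sec.conj}

\noindent
It remains to prove the corollaries stated in the introduction.

\begin{proof}[Proof of Corollary~\ref{cor.FM}]
Suppose that $\alpha_r=\Phi^{-1}\ch_r(\xi_1)$ lies in $F^r$ for all $r$. By Theorem~\ref{MainThm} each $\alpha_r$ is a flat deformation of an algebraic class. Choose a finitely generated field $L\subset K$ over which $X_K$ and the $\alpha_r$ are defined, and such that the families and cycles involved are defined over $\bar L$. Embed $\bar L$ in $\CC$. Under either hypothesis of the corollary, $\alpha_r$ is algebraic over $\CC$.

Every cycle over $\CC$ is algebraically equivalent to one defined over $\bar L$. So $\alpha_r$ is algebraic over a finite extension of $K$, and by pushing forward it is algebraic over $K$. The Chern character identifies $K_0(X_K)_\Q$ with the rational Chow ring, and $K_0(X)\to K_0(X_K)$ is surjective because $X$ is regular. Hence $\sum\alpha_r=\ch(\xi_K)$ for some $\xi\in K_0(X)_\Q$. By \eqref{chcomp}, $\ch(\xi|_{X_1})=\ch(\xi_1)$.

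The Hodge conjecture holds in dimension at most three by the Lefschetz theorem on $(1,1)$-classes and hard Lefschetz. It holds for uniruled fourfolds by Conte and Murre \cite{CM}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.equiv}]
For $n=e=1$ and $A=2$, inequality \eqref{range} holds for all large $p$. So Conjecture~\ref{VHC} implies the $p$-adic statement, by Corollary~\ref{cor.FM}. The converse is the implication of Maulik and Poonen \cite{MP}. We give the argument in order to check that bounded complexity and infinitely many primes suffice.

Let $\sY\to B$ be as in Conjecture~\ref{VHC}, and let $\alpha$ be a horizontal section which is algebraic at $b_0$. We may assume that $B$ is a curve. By specialization of cycles it is enough to show that $\alpha$ is algebraic on the geometric generic fibre. So we may also assume that $B$ is affine, with an \'etale map $z:B\to\A^1$. After scaling, $\alpha(b_0)=\ch([G_1]-[G_2])$ for two vector bundles on $\sY_{b_0}$.

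Spread out $B$, $z$, $b_0$, $\sY\subset\PP^M_B$ and the $G_i$ over a smooth finitely generated $\Z$-algebra $\Lambda\subset\CC$, such that $\alpha$ is defined over $\Lambda_\Q$. Presentations of $\sO_\sY$ and of the $G_i$ by sums of line bundles remain presentations after base change. So all their specializations have complexity at most some $D$.

For all but finitely many $p$ the ring $\Lambda$ has an $\bar{\mathbb F}_p$-point. Choose such a $p$ for which the $p$-adic statement holds with this $D$. The point lifts to an injection $\Lambda\to W=W(\bar{\mathbb F}_p)$: lift \'etale coordinates to algebraically independent elements and apply Hensel's lemma. Choose $u^0\in pW$ transcendental over $\Lambda$. As $z$ is \'etale, there is a $\Lambda$-morphism $\Spec W\langle\lambda\rangle\to B$, congruent to $b_0$ modulo $p$, on which $z=z(b_0)+\lambda u^0$. Let $x$ be its value at $\lambda=1$, and put $X=\sY_x$.

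The $G_i$ restrict to bundles on $X_1$; let $\xi_1$ be their difference. By Proposition~\ref{transport} and \eqref{chcomp} we have $\Phi^{-1}\ch(\xi_1)=\alpha(x)$. This class lies in $F^r$ by the theorem of the fixed part \cite[Sec.~4.1]{DH2}. So it is algebraic, by our choice of $p$. Since $x_K$ lies over the generic point of $B$, the class $\alpha$ is algebraic on the geometric generic fibre.
\end{proof}

\appendix

\section{Parameter spaces}\label{sec.app}

\noindent
We record the two standard finiteness statements used in Section~\ref{sec.main}.

\begin{lem}\label{bounded}
For every $D$ there are a quasi-projective $\Z$-scheme $S_0$, a smooth projective morphism $\sX\to S_0$, a projective morphism $Q\to S_0$ and a $Q$-flat coherent sheaf $\sG$ on $\sX_Q$ with the following property. Every smooth $X\subset\PP^M_V$ of complexity $\le D$ is the pullback of $\sX$ along a point of $S_0(V)$. Every coherent sheaf on $X_n$ of complexity $\le D$ is the pullback of $\sG$ along a point of $Q(V/\pi^n)$ above it.
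\end{lem}

\begin{proof}
The presentations in the definition of complexity are parametrized by finitely many affine spaces over $\Z$. By generic flatness and noetherian induction, their cokernels over fields have finitely many Hilbert polynomials. For the same reason there is $j$ such that the twist of any of these cokernels by $\sO(j)$ is globally generated and has no higher cohomology. Let $S_0$ be the locus of smooth subschemes in the corresponding Hilbert schemes. If $G$ is a sheaf on $X_n$ of complexity $\le D$, then $H^0(G(j))$ is free of bounded rank and generates $G(j)$, by cohomology and base change. So we can take for $Q$ a finite disjoint union of Quot schemes of sheaves $\sO_\sX(-j)^{\oplus q}$.
\end{proof}

\begin{lem}\label{charts}
Let $\sX\to S_0$ be smooth and projective, with $S_0$ quasi-projective over $\Z$, and fix $r$. There are finitely many morphisms $S\to S_0$, each underlying a geometric chart for the pullback of $\sX$, such that every point of $S_0$ with values in a $p$-adic ring lifts to one of them.
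\end{lem}

\begin{proof}
By resolution of singularities \cite{Hi} and noetherian induction, there is a projective morphism from a smooth $\Q$-scheme to $S_{0,\Q}$ through which every field-valued point lifts. Extend it to a projective morphism $S_1\to S_0$ with $S_1$ flat over $\Z$. Every $V$-point lifts to $S_1$ by the valuative criterion, and then lies in a member $\Spec R_1$ of a fixed finite affine open cover.

Choose finitely many $g_j\in R_1$ which generate the unit ideal of $R_{1,\Q}$, such that over each $R_{1,\Q}[1/g_j]$ there are \'etale coordinates and a basis of $H^{2r}_\dR$ adapted to $F^r$. The ideal $(g_j)\subset R_1$ contains an integer $N_0\ge1$. At any $V$-point some $g_j$ has valuation at most $v(N_0)$. The point then extends to the subring $R\subset R_{1,\Q}[1/g_j]$ generated by the image of $R_1$ and by $N_0/g_j$. We have $R_\Q=R_{1,\Q}[1/g_j]$, and suitable integer multiples of the coordinates lie in $R$. Take $S=\Spec R$.
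\end{proof}

\end{document}
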